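# Linear stability with bubbling for the theorems of Serrin and Alexandrov

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove sharp quantitative forms of Serrin's theorem and of Alexandrov's soap bubble theorem for arbitrary bounded smooth open sets in every dimension. The distance from a finite family of equal balls is bounded linearly by an integral deviation of the boundary gradient of the torsion function, or by the $L^1$ deviation of the mean curvature. No bound on curvature, gradient or diameter is assumed, and bubbling is allowed. For a single bubble we also obtain linear stability for Serrin's problem in the uniform norm.

## 1. Introduction

Throughout, $n\ge2$ and $\Omega\subset\mathbb R^n$ is a bounded open set, not necessarily connected, with smooth boundary $\Gamma$ and outer unit normal $\nu$. The mean curvature $H$ is normalized to equal $1$ on the unit sphere. We write $|\Gamma|$ for the area of $\Gamma$, and $\omega_n=|B_1|$. Constants $C,c>0$, including those in $O(\cdot)$, depend only on $n$ unless indicated otherwise.

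The torsion function of $\Omega$ solves
$$-\Delta u=n\ \text{ in }\Omega,\qquad u=0\ \text{ on }\Gamma. \tag{1.1}$$
Put $g=|\nabla u|$ on $\Gamma$. If $g\equiv1$ (Serrin), or if $H\equiv1$ (Alexandrov), then $\Omega$ is a union of unit balls. When these conditions hold only approximately, even a connected set can be close to several balls. This is called *bubbling*.

### Previous results

**Serrin's problem.** Logarithmic and Hölder estimates were obtained by moving planes in [ABR, CMV]. Feldman [F] bounded the symmetric difference from a ball linearly by $\|g-1\|_{L^2}$. Magnanini and Poggesi [MP1, MP2, MP3] bounded the Hausdorff distance, with exponent $1$ for $n=2$, almost $1$ for $n=3$, and $4/(n+1)$ for $n\ge4$. In all these results the constants depend on a priori regularity of $\Omega$.

Gilsbach and Onodera [GO] proved a linear estimate in Hölder norms for perturbations of the ball. They record the expectation that the Hausdorff estimate should be linear. With bubbling, Brandolini, Nitsch, Salani and Trombetti [BNST] obtained non-sharp exponents under a pointwise gradient bound.

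**Alexandrov's theorem.** Sharp estimates are known in the plane [JMPS], and under hypotheses that exclude bubbling [CV, KM, MP1, JMOS, FZ]. With bubbling in higher dimensions, non-sharp estimates were proved by:

- Ciraolo and Maggi [CM], for the uniform deviation of $H$;
- Julin and Niinikoski [JN], for the $L^{n-1}$ deviation;
- Poggesi [P], for $\int_\Gamma(H_0-H)_+$ with $H_0=|\Gamma|/(n|\Omega|)$. His exponent for volume and perimeter is $2/((2n+7)\max\{4,n\})$, and his constant depends on the diameter and on a pointwise lower bound for $H$.

Qualitative compactness for the $L^2$ deviation was proved in [DMMN] under uniform mean convexity. The optimal exponent with bubbling is called "a widely open question" in [P], and is still listed as unknown in [GP].

### New results

For a finite, possibly empty, family $\mathbf x=(x_1,\dots,x_N)$ of points of $\mathbb R^n$, define
$$
\begin{aligned}
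\mathcal D(\Omega;\mathbf x)={}&\Big\|1_\Omega-\sum_i1_{B_1(x_i)}\Big\|_{L^1(\mathbb R^n)}+\big||\Gamma|-Nn\omega_n\big|\\
&+\int_\Gamma\min\Big\{1,\ \min_i\Big(\big||x-x_i|-1\big|+|\nu-(x-x_i)|^2\Big)\Big\},
\end{aligned}
$$
and let $\mathcal D(\Omega)=\inf_{\mathbf x}\mathcal D(\Omega;\mathbf x)$. The first term controls both $|\Omega\,\triangle\bigcup_iB_1(x_i)|$ and the overlaps of the balls. The last controls the position and the normal of $\Gamma$.

Let $\ell(t)=\int_1^ts^{-1/(n-1)}\,ds$, and define the Serrin deficit
$$\delta(\Omega)=\int_\Gamma\big(|g-1|+g\,\ell(g)_+\big)\ \le\ \int_\Gamma|g^2-1|.$$
For $n\ge3$ it is comparable to $\int_\Gamma|g^{2-1/(n-1)}-1|$.

**Theorem 1 (Serrin).** For every $\Omega$,
$$\mathcal D(\Omega)\le C\big(1+\min\{|\Omega|,\operatorname{diam}\Omega\}\big)\,\delta(\Omega).$$

Since $\int_\Gamma g=n|\Omega|$, we have $|\Gamma|\le2n|\Omega|+\|g-1\|_{L^2}^2$. So if $|\Omega|\le V_0$ and $\|g-1\|_{L^2}\le1$, then $\mathcal D(\Omega)\le C(n,V_0)\|g-1\|_{L^2}$.

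**Theorem 2 (Serrin, uniform norm).** Let $|\Omega|\le V_0$. Suppose that either $V_0<2\omega_n$, or $\Omega$ is connected and satisfies an interior ball condition of radius $r$. There is $\varepsilon_0>0$, depending only on $n$, $V_0$ and, in the second case, $r$, with the following property. If $|g-1|\le\varepsilon\le\varepsilon_0$ on $\Gamma$, then for some $x_1$,
$$B_{1-C\varepsilon}(x_1)\subset\Omega\subset B_{1+C\varepsilon}(x_1).$$

**Theorem 3 (Alexandrov).** For every $\Omega$, with $\varepsilon=\int_\Gamma(1-H)_+$,
$$\mathcal D(\Omega)\le C\Big(\varepsilon+\varepsilon^{\frac n{n-1}}+\big(|\Gamma|-n|\Omega|\big)_+\Big). \tag{1.2}$$
Moreover,
$$\mathcal D(\Omega)\le C(1+|\Gamma|)\int_\Gamma|H-1|. \tag{1.3}$$

Every set can be rescaled so that $H_0=1$. Then (1.2) gives
$$\mathcal D(\Omega)\le C(n)\int_\Gamma(H_0-H)_+$$
whenever the integral is at most $1$. The constant does not even depend on the number of bubbles.

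**Corollary 4.** Let $|\Omega|=\omega_n$, $|\Gamma|\le P_0$ and $\lambda\in\mathbb R$. There are $N\ge1$ balls $B^1,\dots,B^N$ of radius $N^{-1/n}$ such that
$$\Big\|1_\Omega-\sum_i1_{B^i}\Big\|_{L^1}+\big||\Gamma|-N^{1/n}n\omega_n\big|\le C(n,P_0)\,\|H-\lambda\|_{L^1(\Gamma)}.$$

This covers, in every dimension, the $L^2$ deviation that arises in volume-preserving mean curvature flow. To my knowledge, even the qualitative form of Corollary 4 is new for $n\ge3$.

The linear rates and the size factors are optimal (Section 6). By approximation, Theorems 1 and 3 and Corollary 4 also hold for $C^2$ sets.

### Method

We start from Weinberger's $P$-function [W] and from integral identities of the kind used in [R, MP1, F]. There are two new ingredients.

The first is a rigidity estimate (Proposition 5), which bounds $\mathcal D$ linearly by an energy. It localizes in the *values* of $x+\nabla u$, which is approximately the centre of the bubble containing $x$. This separates touching bubbles, and it requires no Poincaré or trace inequality on $\Omega$.

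The second is used for Theorem 3. We replace (1.1) by a quasilinear problem whose boundary flux is at most $4$ on every domain. Reilly's identity then needs only $L^1$ information on $H$.

## 2. A rigidity estimate

In this section $u\in C^\infty(\overline\Omega)$ is any function with $u\ge0$ and $u|_\Gamma=0$. Thus $\nabla u=-g\nu$ on $\Gamma$, where $g=|\nabla u|$. Set
$$z=x+\nabla u,\qquad A=Dz=I+D^2u,\qquad Q=\tfrac12(|\nabla u|^2-1)+u,$$
and let $U_y(x)=\frac12(1-|x-y|^2)$. Direct computation gives $\nabla Q=A\nabla u$ and
$$\nabla(u-U_y)=z-y,\qquad u-U_y=Q+(x-y)\cdot(z-y)-\tfrac12|z-y|^2. \tag{2.1}$$
On any open set where $-\Delta u=n$,
$$\operatorname{tr}A=0,\qquad\Delta z=0,\qquad\Delta Q=|A|^2. \tag{2.2}$$
If $-\Delta u=n$ on the support of $F\in C^2(\overline\Omega)$, Green's formula reads
$$\int_\Gamma Fg=n\int_\Omega F+\int_\Omega u\,\Delta F. \tag{2.3}$$

**Proposition 5.** Suppose $-\Delta u=n$ on $G=\{x\in\overline\Omega:|Q|<1/8\}$, and put
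$$E=\int_Gu|A|^2+\int_\Omega\min\{|Q|,1\}+\int_\Gamma\min\{|Q|,1\}.$$
There is a family $\mathbf x=(x_1,\dots,x_N)$ with $N\le C|\Omega|$ such that
$$\mathcal D(\Omega;\mathbf x)\le CE,\qquad\Big\|u1_\Omega-\sum_i(U_{x_i})_+\Big\|_{L^1}\le C(1+\max u)E.$$

### 2.1. Two lemmas

On $G$ we have $\frac34<|\nabla u|^2+2u<\frac54$. Fix $\tau=\frac1{2(n+3)}$.

Call $F$ *admissible* if $F=\Phi(z,Q)$, where $\Phi\ge0$ is smooth, $\|\Phi\|_{C^2}\le C$, and $\Phi(\cdot,t)=0$ for $|t|\ge1/10$. By (2.2) and the chain rule,
$$|\nabla F|\le C|A|\,|\nabla\Phi(z,Q)|,\qquad|\Delta F|\le C|A|^2. \tag{2.4}$$

**Lemma 6.** For admissible $F$,
$$\int_\Omega F+\int_\Gamma F\le C\int_{\{u\ge\tau\}}F+C\int_{\operatorname{supp}F}u|A|^2.$$

*Proof.* Both $u^2$ and its gradient vanish on $\Gamma$. Hence
$$\int_\Omega F\big(1+2Q-(n+2)u\big)=\int_\Omega F\,\Delta\frac{u^2}2=\frac12\int_\Omega u^2\Delta F.$$
On $G$ the weight on the left is bounded, and it is at least $1/4$ where $u<\tau$. This bounds $\int_\Omega F$. The boundary estimate follows from (2.3), since $g\ge\sqrt3/2$ on $G\cap\Gamma$. ∎

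**Lemma 7.** Let $0<r<R$ and $v\in C^2(\overline{B_R})$. There is $p\in\mathbb R^n$ such that
$$\|v-p\cdot x\|_{L^1(B_r)}\le C(n,r,R)\big(\|\Delta v\|_{L^1(B_R)}+\|v-x\cdot\nabla v\|_{L^1(B_R)}\big).$$

*Proof.* Constants here may depend on $r$ and $R$. The Newtonian potential of $1_{B_R}\Delta v$ has $W^{1,1}(B_R)$ norm at most $C\|\Delta v\|_{L^1}$. After subtracting it, we may assume that $v$ is harmonic.

Expand $v=\sum_jv_j$ in homogeneous harmonic polynomials. Then $v-x\cdot\nabla v=\sum_j(1-j)v_j$ is harmonic. Orthogonality and the mean value property give
$$\|v-v_1\|_{L^2(B_r)}\le\|v-x\cdot\nabla v\|_{L^2(B_r)}\le C\|v-x\cdot\nabla v\|_{L^1(B_R)}.\qquad∎$$

### 2.2. Locating the bubbles

Define the concentric balls $K'_y=\{U_y>\tau/2\}\Subset K_y=\{U_y>\tau/4\}$ and the sets
$$G(y,s)=\{x\in\overline\Omega:\ |z-y|\le s,\ |Q|\le s\}.$$
Fix $\sigma=\sigma(n)\in(0,\tau/240]$ so small that
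$$K'_{y'}\subset K_y\quad\text{and}\quad|K_y\cup K_{y'}|<\tfrac32|K_y|\qquad\text{whenever }|y-y'|\le10\sigma. \tag{2.5}$$
Let $s\le10\sigma$. On $G(y,s)$ we have $|x-y|\le|\nabla u|+s<1.2$, so (2.1) gives $|u-U_y|\le3s\le\tau/8$. Therefore
$$u\ge\tau/8\ \text{ on }G(y,s)\cap\overline{K_y},\qquad G(y,s)\cap\{u\ge\tau\}\subset K_y'. \tag{2.6}$$

In particular, $G(y,s)\cap\overline{K_y}$ is a compact subset of $\Omega$. Suppose $f=\Phi(z,Q)$ vanishes outside $G(y,s)$ and $\operatorname{Lip}\Phi\le C$. Its extension by zero is then Lipschitz on the whole ball $K_y$, even if $K_y\not\subset\Omega$, and
$$\int_{K_y}|\nabla f|^2\le C\int_{G(y,s)}u|A|^2. \tag{2.7}$$
We will use Poincaré's inequality $\int_{K_y}|f-f_0|^2\le C\int_{K_y}|\nabla f|^2$. Here $f_0$ may be the mean of $f$, or any value that $f$ takes on at least a quarter of $K_y$.

Call $y$ *occupied* if $|G(y,\sigma)\cap K_y|\ge\frac34|K_y|$. If $y,y'$ are occupied and $|y-y'|\le10\sigma$, then $G(y,\sigma)$ meets $G(y',\sigma)$ by (2.5), so $|y-y'|\le2\sigma$.

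Choose a maximal family $y_1,\dots,y_N$ of occupied points with mutual distances greater than $10\sigma$. The sets $G_i=G(y_i,4\sigma)$ are disjoint and have measure at least $c$, so $N\le C|\Omega|$. Every occupied point lies within $2\sigma$ of some $y_i$.

Fix $\theta\in C_c^\infty((-4\sigma,4\sigma))$ with $0\le\theta\le1$ and $\theta=1$ on $[-3\sigma,3\sigma]$. Put
$$\zeta_i=\theta(|z-y_i|)\,\theta(Q).$$
We claim that
$$\int_\Omega\Big(1-\sum_i\zeta_i\Big)+\int_\Gamma\Big(1-\sum_i\zeta_i\Big)\le CE. \tag{2.8}$$

If $y$ is not occupied, then $f=(\sigma-\max\{|z-y|,|Q|\})_+$ vanishes on at least a quarter of $K_y$. By (2.7) and Poincaré's inequality,
$$|G(y,\sigma/2)\cap K_y|\le C\int_{G(y,\sigma)}u|A|^2. \tag{2.9}$$
Let
$$Z=\{u\ge\tau,\ |Q|\le\sigma/2,\ |z-y_i|\ge3\sigma\text{ for all }i\}.$$
If $x\in Z$ and $|y-z(x)|\le\sigma/2$, then $y$ is not occupied, and $x\in G(y,\sigma/2)\cap K_y$ by (2.6). Integrating (2.9) over the unoccupied $y$ and using Fubini's theorem gives $|Z|\le CE$.

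The function $F=\theta(Q)-\sum_i\zeta_i$ is admissible, because the cutoffs have disjoint supports. It satisfies
$$\int_{\{u\ge\tau\}}F\le|Z|+|\{|Q|>\sigma/2\}|\le CE.$$
Lemma 6 and the bound $1-\theta(Q)\le C\min\{|Q|,1\}$ now prove (2.8).

### 2.3. The linear estimate for one bubble

Fix $i$. Write $\zeta=\zeta_i$, $K=K_{y_i}$, and
$$e=e_i=\int_{G_i}\big(u|A|^2+|Q|\big)+\int_{\Gamma\cap G_i}|Q|.$$
Then $\sum_ie_i\le E$. We will find $x_i$ such that, with $k=u-U_{x_i}$,
$$\int_\Omega\zeta|k|+\int_\Gamma\zeta\big(|k|+|z-x_i|^2\big)+\|\zeta1_\Omega-1_{B_1(x_i)}\|_{L^1}+\Big|\int_\Gamma\zeta-n\omega_n\Big|\le Ce. \tag{2.10}$$

Since $G_i\subset B_2(y_i)$, Lemma 6 gives $\int_\Omega\zeta+\int_\Gamma\zeta\le C(1+e)$. So if $e$ exceeds a fixed dimensional constant, (2.10) holds with $x_i=y_i$. Assume from now on that $e$ is small.

**Step 1: the cutoff costs $O(e)$.** The function
$$\min\big\{\sigma,(2\sigma-\max\{|z-y_i|,|Q|\})_+\big\}$$
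equals $\sigma$ on at least three quarters of $K$ and vanishes outside $G(y_i,2\sigma)$. Hence (2.7) gives
$$|K\setminus G(y_i,2\sigma)|\le Ce. \tag{2.11}$$

Write $\zeta=\Theta(z,Q)$. The admissible function $F=|\nabla\Theta|^2(z,Q)$ is supported in $G_i\setminus G(y_i,2\sigma)$. By Lemma 6, (2.6) and (2.11), $\int_\Omega F\le Ce$. By (2.4) and Cauchy–Schwarz,
$$\int_\Omega u\big(|\nabla\zeta|+|\Delta\zeta|\big)\le Ce. \tag{2.12}$$

Let $\phi$ be Lipschitz on $\overline\Omega$, with $|\phi|+|\nabla\phi|\le C$ a.e. on $G_i$. The divergence theorem for $\phi(\zeta\nabla u-u\nabla\zeta)$ and (2.12) give
$$\int_\Gamma\zeta\phi g=\int_\Omega\zeta\big(n\phi-\nabla\phi\cdot\nabla u\big)+O(e). \tag{2.13}$$

**Step 2: a provisional centre.** Let $\bar y-y_i$ be the mean over $K$ of $\zeta(z-y_i)$, extended by zero. Then $|\bar y-y_i|\le4\sigma$. Poincaré's inequality, (2.7) and (2.11) give $\int_{K\cap\Omega}\zeta|z-\bar y|^2\le Ce$. By Lemma 6 and (2.6),
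$$\int_\Omega\zeta|z-\bar y|^2+\int_\Gamma\zeta|z-\bar y|^2\le Ce. \tag{2.14}$$

**Step 3: correcting the centre.** Translate so that $\bar y=0$. Let $k_0=u-U_0$, and let $v=\zeta k_0$, extended by zero. Since $G_i\subset G(0,8\sigma)$, (2.6) shows that $u\ge\tau/8$ on $G_i\cap\overline{K_0}$ and that $v$ is smooth on $\overline{K_0}$. By (2.1) and (2.2),
$$\Delta v=k_0\Delta\zeta+2z\cdot\nabla\zeta,\qquad v-x\cdot\nabla v=\zeta\big(Q-\tfrac12|z|^2\big)-k_0\,x\cdot\nabla\zeta.$$
Both functions have $L^1(K_0)$ norm $O(e)$, by (2.12) and (2.14). Lemma 7 gives $p$ with $\|v-p\cdot x\|_{L^1(K_0')}\le Ce$.

Also $|v|\le C\zeta(|Q|+|z|)$, so $\|v\|_{L^1}\le C\sqrt e$. Thus $|p|\le C\sqrt e\le\sigma$.

Set $x_i=\bar y+p$. Then (2.14) still holds with $x_i$ in place of $\bar y$. Moreover,
$$\zeta k=(v-p\cdot x)+(1-\zeta)\,p\cdot x+\tfrac12\zeta|p|^2.$$
By (2.5) and (2.6), $G_i\cap\{u\ge\tau\}\subset K_0'\subset K$. Using (2.11), we obtain
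$$\int_{\{u\ge\tau\}}\zeta|k|\le Ce. \tag{2.15}$$

**Step 4: passing to the boundary.** Now translate so that $x_i=0$. By (2.1), $\nabla k=z$ and $x\cdot z=k-Q+\frac12|z|^2$. Since $\nabla u=z-x$, it follows that almost everywhere
$$-\nabla|k|\cdot\nabla u=|k|-\operatorname{sgn}(k)\big(Q+\tfrac12|z|^2\big).$$
The last term, multiplied by $\zeta$, has $L^1$ norm $O(e)$. Taking $\phi=u|k|$ in (2.13) therefore gives
$$\int_\Omega\zeta|k|\big(1+2Q-(n+3)u\big)=O(e).$$
The weight is at least $1/4$ where $u<\tau$. Together with (2.15), this bounds $\int_\Omega\zeta|k|$. Taking $\phi=|k|$ in (2.13) then bounds $\int_\Gamma\zeta|k|$. Consequently
$$\int_\Omega\zeta|k|+\int_\Gamma\zeta|k|+\int_\Omega\zeta|x\cdot z|\le Ce. \tag{2.16}$$
Note that on $\Gamma$ we have $2|k|=\big||x|^2-1\big|\ge\big||x|-1\big|$.

**Step 5: volume and area.** Take $\phi=\frac12(|x|^2-1)_+$ in (2.13). On $\Gamma$ we have $\phi\le|k|$. For $|x|>1$,
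$$n\phi-\nabla\phi\cdot\nabla u=n\phi+|x|^2-x\cdot z\ge1-|x\cdot z|.$$
Thus (2.16) gives $\int_{\Omega\setminus B_1}\zeta\le Ce$.

Next take $\phi=1-\max\{|x|,\frac12\}^{-n}$. Then $|\phi|\le C|k|$ on $\Gamma$, and almost everywhere
$$|\nabla\phi\cdot z|\le C|x\cdot z|,\qquad n\phi+x\cdot\nabla\phi=n-n2^n1_{B_{1/2}}.$$
Since $B_{1/2}\subset K$, the estimates (2.13), (2.16) and (2.11) give
$$\int_\Omega\zeta=2^n\int_{\Omega\cap B_{1/2}}\zeta+O(e)=\omega_n+O(e).$$
Hence
$$\|\zeta1_\Omega-1_{B_1}\|_{L^1}=\omega_n-\int_\Omega\zeta+2\int_{\Omega\setminus B_1}\zeta\le Ce.$$

Finally take $\phi=1$. Since $|g-1|\le2|Q|$ on $\Gamma$, we get $\int_\Gamma\zeta=n\omega_n+O(e)$. This proves (2.10).

### 2.4. Proof of Proposition 5

On $\Gamma\cap G_i$,
$$|\nu-(x-x_i)|^2\le2|z-x_i|^2+2|g-1|^2\le2|z-x_i|^2+4|Q|.$$
Summing (2.10) over $i$ and using (2.8) gives $\mathcal D(\Omega;\mathbf x)\le CE$. The estimate for $u$ follows in the same way from
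$$u1_\Omega-\sum_i(U_{x_i})_+=\Big(1-\sum_i\zeta_i\Big)u1_\Omega+\sum_i\Big[\zeta_i1_\Omega(u-U_{x_i})+\big(\zeta_i1_\Omega-1_{B_1(x_i)}\big)U_{x_i}\Big].\qquad∎$$

## 3. Proof of Theorem 1

To avoid dependence on the diameter, we use a substitute for the position field. By a *cube* we mean a set $j+[0,1)^n$ with $j\in\mathbb Z^n$.

**Lemma 8.** Let $W$ be a union of $M$ cubes. There is a smooth vector field $X$ such that $DX$ is diagonal, $0\le DX\le I$, $DX=I$ on $W$, and $|X|\le CM$.

*Proof.* For each $j$, choose $\varphi_j\in C_c^\infty(\mathbb R;[0,1])$ equal to $1$ on the $j$-th projection of $W$, with $\int\varphi_j\le2M$. Put $X^j(x)=\int_{-\infty}^{x^j}\varphi_j$. ∎

Fix a smooth nondecreasing function $\eta$ with $\eta(t)=t$ for $t\le1/2$ and $\eta$ constant on $[1,\infty)$. Since $Q\ge-1/2$, the quantity $|\eta(Q)|$ is comparable to $\min\{|Q|,1\}$.

Now let $u$ solve (1.1), and write $\delta=\delta(\Omega)$. On $\Gamma$ we have $Q=(g^2-1)/2$, so
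$$\int_\Gamma|\eta(Q)|(1+g)\le C\int_\Gamma|g-1|\le C\delta. \tag{3.1}$$

**Step 1: the region $Q>0$.** Put $\rho=\sqrt{1+2Q}$, which is positive on $\overline\Omega$ by Hopf's lemma, and let $w=\ell(\rho)$. The matrix $A$ is symmetric and traceless, and $|\nabla u|\le\rho$. Hence
$$|\nabla\rho|^2=\rho^{-2}|A\nabla u|^2\le\tfrac{n-1}n|A|^2.$$
Using $\rho\Delta\rho+|\nabla\rho|^2=|A|^2$, we find
$$\Delta w=\rho^{-\frac n{n-1}}\Big(|A|^2-\tfrac n{n-1}|\nabla\rho|^2\Big)\ge0.$$
This is the analogue of the Stein–Weiss inequality for harmonic gradients [SW].

For smooth convex nondecreasing $\psi$ with $0\le\psi(t)\le t_+$, (2.3) gives
$$n\int_\Omega\psi(w)+\int_\Omega u\big(\psi'(w)\Delta w+\psi''(w)|\nabla w|^2\big)\le\int_\Gamma g\,\ell(g)_+\le\delta.$$
First let $\psi\to t_+$. Then take $\psi(t)=\int_0^{t_+}e^{-1/s}ds$, and note that $|A|^2\le C(\Delta w+|\nabla w|^2)$ where $1/2\le Q\le1$. These two choices yield
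$$\int_\Omega\eta(Q)_++\int_{\{1/2\le Q\le1\}}u|A|^2\le C\delta. \tag{3.2}$$

Set $S=\delta+\int_\Omega Q_-$, where $Q_-=\max\{-Q,0\}$. Apply (2.3) to $\eta(Q)$, whose Laplacian is $\eta'(Q)|A|^2+\eta''(Q)|A\nabla u|^2$. By (3.1) and (3.2),
$$\int_\Omega u\,\eta'(Q)|A|^2\le CS. \tag{3.3}$$
Thus $E\le CS$. Proposition 5 provides $\mathbf x$ with $N\le C|\Omega|$ and $\mathcal D(\Omega;\mathbf x)\le CS$. It remains to bound $S$.

**Step 2: a truncated Pohozaev identity.** Let
$$T=u\,\eta'(Q)A-\eta(Q)I.$$
Since $\operatorname{div}A=0$ and $\nabla Q=A\nabla u$,
$$\operatorname{div}T=u\,\eta''(Q)A^2\nabla u,\qquad\operatorname{tr}T=-n\eta(Q),\qquad T\nu=-\eta(Q)\nu\ \text{ on }\Gamma.$$
By (3.1) and (3.2), every smooth field $X$ satisfies
$$\Big|\int_\Omega T:DX\Big|\le C\delta\sup_\Omega|X|. \tag{3.4}$$
Also, $Q_-=\eta(Q)_+-\eta(Q)$ gives
$$S\le C\delta+\frac1n\int_\Omega\operatorname{tr}T. \tag{3.5}$$
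Choosing $X=x-x_0$ with $x_0\in\Omega$ proves $S\le C(1+\operatorname{diam}\Omega)\delta$.

**Step 3: replacing diameter by volume.** Let $0<\kappa<1/2$. Let $W$ be the union of the cubes $q$ that meet some $B_2(x_i)$ or satisfy $|\Omega\cap q|\ge\kappa$. There are at most $C|\Omega|/\kappa$ of them.

In every other cube, the relative isoperimetric inequality gives $|\Omega\cap q|\le C\kappa^{1/n}|\Gamma\cap q|$. The boundary integrand in $\mathcal D(\Omega;\mathbf x)$ equals $1$ on these cubes. Summing over them,
$$|\Omega\setminus W|\le C\kappa^{1/n}S.$$
Since $0\le u\,\eta'(Q)\le C$, Cauchy–Schwarz and (3.3) give $\int_{\Omega\setminus W}|T|\le C\kappa^{1/(2n)}S$.

Take $X$ from Lemma 8. Then $T:DX=\operatorname{tr}T$ on $W\cap\Omega$, so (3.4) and (3.5) imply
$$S\le C\delta+C\kappa^{-1}|\Omega|\,\delta+C\kappa^{1/(2n)}S.$$
Choosing $\kappa=\kappa(n)$ small gives $S\le C(1+|\Omega|)\delta$. ∎

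## 4. Proof of Theorem 2

We may assume $\varepsilon>0$. We write $o(1)$ for quantities that tend to zero with $\varepsilon_0$, uniformly in $\Omega$.

Since $(1-\varepsilon)|\Gamma|\le n|\Omega|$, we have $\delta\le C|\Omega|\varepsilon$. The isoperimetric inequality also gives $|\Omega|\ge(1-\varepsilon)^n\omega_n$. As $Q$ is subharmonic,
$$|\nabla u|^2+2u\le(1+\varepsilon)^2. \tag{4.1}$$
Extend $u$ by zero; it is then $2$-Lipschitz on $\mathbb R^n$. Section 3 and Proposition 5 give
$$\mathcal D(\Omega;\mathbf x)+\Big\|u-\sum_i(U_{x_i})_+\Big\|_{L^1}\le C(1+|\Omega|)^2\varepsilon. \tag{4.2}$$
Hence $1\le N\le CV_0$, and $|x_i-x_j|\ge2-o(1)$ for $i\ne j$. By the Lipschitz bound, $\|u-\sum_i(U_{x_i})_+\|_{L^\infty}=o(1)$.

**There is one bubble.** If $V_0<2\omega_n$, this follows from (4.2). In the other case we may assume $r\le1/8$. The set
$$\Omega'=\{x\in\Omega:\operatorname{dist}(x,\Gamma)\ge r/2\}$$
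is a retract of $\Omega$ along inner normals, so it is connected. It contains every $x_i$, because $u(x_i)\ge1/4$. Comparison with balls gives $u\ge r^2/8$ on $\Omega'$, whereas $u=o(1)$ on $\partial B_1(x_1)$. Therefore $N=1$.

In particular $|\Omega|\le2\omega_n$, so the right side of (4.2) is at most $C\varepsilon$. Put $x_1=0$ and $r_0=1-\frac1{8n}$. For small $\varepsilon_0$, the uniform estimate gives $B_{(1+r_0)/2}\subset\Omega$. The function $u-U_0$ is harmonic there, so
$$|u-U_0|\le C\varepsilon\quad\text{on }\overline{B_{r_0}}. \tag{4.3}$$

**The inner inclusion.** By (4.1), $h=\sqrt{(1+2\varepsilon)^2-2u}$ is $1$-Lipschitz on $\mathbb R^n$. By (4.3), $h\le r_0+C\varepsilon$ on $\partial B_{r_0}$. Hence $h(x)\le|x|+C\varepsilon$ for $|x|\ge r_0$. Since $h=1+2\varepsilon$ outside $\Omega$, we get $B_{1-C\varepsilon}\subset\Omega$.

**The outer inclusion.** Let $R=1+t=\max_{\overline\Omega}|x|$, and assume $t>0$. Suppose that $v\ge0$ is smooth on an annulus $R'\le|x|\le R$, with
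$$-\Delta v\ge n,\qquad v=0\ \text{ and }\ |\nabla v|=1-2\varepsilon\ \text{ on }\partial B_R.$$
Then $v<u$ somewhere on $\partial B_{R'}$. Otherwise the maximum principle gives $u\le v$ in the annulus, and so $g\le1-2\varepsilon$ at a point of $\Gamma\cap\partial B_R$.

First apply this to $v=(1-2\varepsilon)s-\frac n2s^2$, where $s=R-|x|$ and $0\le s\le\min\{t,\frac1{4n}\}$. Here $v\ge s/2$, while $u=o(1)$ outside $B_1$. Hence $t=o(1)$, and we may assume $t\le\frac1{8n}$.

Then apply it on $r_0\le|x|\le R$ to
$$v=\frac{R^2-|x|^2}2-(t+2\varepsilon)\int_{|x|}^R(R/s)^{n-1}ds.$$
Since $(R/r_0)^{n-1}\le2$, this function is radially decreasing, hence nonnegative. It satisfies $v-U_0\ge t/2-\varepsilon$ on $\partial B_{r_0}$. By (4.3), $t\le C\varepsilon$. ∎

## 5. Proofs of Theorem 3 and Corollary 4

### 5.1. A torsion problem with bounded boundary flux

Fix a smooth nonincreasing function $\chi:\mathbb R\to[0,1]$ with $\chi=1$ on $(-\infty,2]$ and $\chi=0$ on $[3,\infty)$. Fix a smooth convex function $\beta\ge0$ on $[0,\infty)$ that vanishes on $[0,2]$, is affine on $[3,\infty)$, and has $\beta(3)=1$.

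Let $d=\operatorname{dist}(\cdot,\Gamma)$ in $\overline\Omega$. Choose $d_0>0$, depending on $\Omega$, so small that on $\{d\le d_0\}$ the function $d$ is smooth and $1/d_0\ge n+4|\Delta d|$. Set
$$b(s)=s+\frac3{d_0}\beta(s),\qquad a=b^{-1},\qquad\mathcal F(\xi)=\int_0^{|\xi|}a(t)\,dt.$$
The function $\mathcal F$ is smooth and equals $|\xi|^2/2$ for $|\xi|\le2$. Its Hessian is bounded and uniformly positive definite.

Let $u\in H_0^1(\Omega)$ minimize the strictly convex functional $\int_\Omega\big(\mathcal F(\nabla u)-n\int_0^u\chi\big)$. With $V=\nabla\mathcal F(\nabla u)$,
$$-\operatorname{div}V=n\chi(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\Gamma. \tag{5.1}$$
Testing with $u_-$ and $(u-3)_+$ gives $0\le u\le3$. The equation is uniformly elliptic with bounded right side, so $u\in C^{1,\alpha}(\overline\Omega)$ by [L, Theorem 1]. Schauder theory then gives $u\in C^\infty(\overline\Omega)$. We use this regularity only qualitatively, and no constant below depends on $d_0$.

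On $\Gamma$ we have $V=-m\nu$ with $m=a(g)$. We claim that
$$0\le m\le4. \tag{5.2}$$
On $\{d\le d_0\}$, let $\bar u=\int_0^db(4-s/d_0)\,ds$. Its flux is $\nabla\mathcal F(\nabla\bar u)=(4-d/d_0)\nabla d$, whose divergence is at most $-n$. Also $\bar u=0$ on $\Gamma$, and $\bar u\ge d_0b(3)\ge3$ on $\{d=d_0\}$. The comparison principle gives $u\le\bar u$ in this strip. So $g\le b(4)$, which is (5.2).

### 5.2. Reilly's identity on a superlevel set

Define
$$M=DV+\chi(u)I,\qquad Y=MV,\qquad\widetilde Q=\int_0^{|V|}b+\int_0^u\chi-\frac12.$$
Here $(DV)_{ij}=\partial_jV_i$, and $\widetilde Q$ is the usual $P$-function of a quasilinear equation (compare [GL]). We need three facts.

First, let $L=D^2\mathcal F(\nabla u)$. The matrix $M=LD^2u+\chi(u)I$ is traceless and similar to a symmetric matrix, so $\operatorname{tr}(M^2)\ge0$. Differentiating (5.1) gives
$$\operatorname{div}Y=\operatorname{tr}(M^2)+(n-1)|\chi'(u)|\,V\cdot\nabla u\ge0. \tag{5.3}$$

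Second, $\nabla\widetilde Q=M^T\nabla u$ and $MB=BM^T$ holds with $B=L$. Since $\mathcal F$ is radial, $V=\mu L\nabla u$ for a positive function $\mu$. Thus $Y=\mu L\nabla\widetilde Q$, and
$$Y\cdot\nabla\widetilde Q\ge0. \tag{5.4}$$

Third, the tangential divergence of $V=-m\nu$ on $\Gamma$ is $-(n-1)Hm$. Since $\operatorname{div}V=-n$ there, $\nu\cdot M\nu=(n-1)(Hm-1)$. By (5.2),
$$Y\cdot\nu=(n-1)m(1-Hm)\le(n-1)\big(m(1-m)+16(1-H)_+\big). \tag{5.5}$$

Apply the divergence theorem to $\min\{1,j\widetilde Q_+\}\,Y$, use (5.4), and let $j\to\infty$. On $\Gamma$, $\widetilde Q>0$ exactly where $m>1$. We obtain
$$\int_{\{\widetilde Q>0\}}\operatorname{div}Y\le\int_{\Gamma\cap\{m>1\}}Y\cdot\nu.$$
Wherever $\chi'(u)\ne0$ we have $u>2$, and hence $\widetilde Q>0$. So (5.3) and (5.5) give
$$J+\int_\Gamma(m-1)_+\le16\varepsilon,\qquad J:=\int_\Omega|\chi'(u)|\,V\cdot\nabla u. \tag{5.6}$$

### 5.3. Proof of (1.2)

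Put $S=\varepsilon+\varepsilon^{n/(n-1)}+(|\Gamma|-n|\Omega|)_+$.

Testing (5.1) with $1-\chi(u)$ gives $n\int_\Omega\chi(u)(1-\chi(u))=J$. The function $f=\min\{1,(2-4\chi(u))_+\}$ vanishes near $\Gamma$. Since $|\nabla u|\le1+V\cdot\nabla u$,
$$\int_\Omega|\nabla f|\le C\big|\{\tfrac14<\chi(u)<\tfrac12\}\big|+4J\le CJ.$$
Sobolev's inequality gives $|\{\chi(u)\le\frac14\}|\le CJ^{n/(n-1)}$. Therefore
$$\int_\Omega(1-\chi(u))\le C\big(J+J^{\frac n{n-1}}\big)\le CS. \tag{5.7}$$

Integrating (5.1) gives $\int_\Gamma m=n\int_\Omega\chi(u)$. By (5.6) and (5.7),
$$\int_\Gamma|m-1|=|\Gamma|-n\int_\Omega\chi(u)+2\int_\Gamma(m-1)_+\le CS.$$
It follows from (5.5) that $\int_\Omega\operatorname{div}Y\le CS$.

Define $A$ and $Q$ from this $u$ as in Section 2. Near the set $\{Q\le1\}$ we have $|\nabla u|<2$ and $u<2$. There $V=\nabla u$, $-\Delta u=n$ and $\operatorname{div}Y=|A|^2$. On $\Gamma$, either $m=g\le2$ or $m>2$, so $\min\{|Q|,1\}\le2|m-1|$. Using (5.3), we get
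$$\int_{\{Q\le1\}}|A|^2+\int_\Gamma\min\{|Q|,1\}\le CS. \tag{5.8}$$

It remains to bound $Q$ in the interior. Let $f_s=(\eta(Q)^2+s^2)^{1/2}$, with $\eta$ as in Section 3. Its gradient is supported in $\{Q\le1\}$. By convexity,
$$\Delta f_s\ge-|\Delta(\eta(Q))|\ge-C|A|^21_{\{Q\le1\}}.$$
The divergence theorem for $u\nabla f_s-f_sV$ gives
$$n\int_\Omega\chi(u)f_s=\int_\Gamma mf_s-\int_\Omega u\,\Delta f_s.$$
Let $s\to0$ and use (5.2), (5.7) and (5.8). This gives $\int_\Omega\min\{|Q|,1\}\le CS$.

Thus $E\le CS$. Proposition 5 provides a family $\mathbf x$ with
$$\mathcal D(\Omega;\mathbf x)\le CS,\qquad N\le C|\Omega|. \tag{5.9}$$
This proves (1.2). ∎

### 5.4. Proof of (1.3)

Write $P=|\Gamma|$ and $\varepsilon_1=\int_\Gamma|H-1|$. If $\varepsilon_1\ge1+P$, use the empty family. The isoperimetric inequality gives $\mathcal D(\Omega)\le|\Omega|+2P\le C(1+P)^2$, which suffices.

Otherwise (5.9) gives
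$$D:=\mathcal D(\Omega;\mathbf x)\le C(1+P)\varepsilon_1+C(P-n|\Omega|)_+. \tag{5.10}$$
We may assume $n|\Omega|<P$, so that $N\le CP$.

Let $0<\kappa<1$, and let $3q$ denote the concentric triple of a cube $q$. Let $W$ be the union of the cubes for which $|\Gamma\cap q|\ge\kappa$ or $3q$ meets some $B_2(x_i)$. There are at most $CP/\kappa$ of them.

The Michael–Simon inequality [MS] states that
$$\|\varphi\|_{L^{(n-1)/(n-2)}(\Gamma)}\le C\int_\Gamma\big(|\nabla\varphi|+|H\varphi|\big).$$
For $n=2$ it holds with the $L^\infty$ norm, because every closed curve has total absolute curvature at least $2\pi$. Applying it to a cutoff between $q$ and $3q$ gives, for every cube outside $W$,
$$|\Gamma\cap q|\le C\kappa^{\frac1{n-1}}\int_{\Gamma\cap3q}(1+|H-1|).$$
These triples have bounded overlap and avoid all the balls $B_2(x_i)$. Hence $|\Gamma\setminus W|\le C\kappa^{1/(n-1)}(D+\varepsilon_1)$.

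Take $X$ from Lemma 8. Its tangential divergence is nonnegative and equals $n-1$ on $\Gamma\cap W$. Therefore
$$|\Gamma\cap W|\le\frac1{n-1}\int_\Gamma\operatorname{div}_\Gamma X=\int_\Gamma HX\cdot\nu\le\int_\Omega\operatorname{div}X+\varepsilon_1\sup|X|.$$
Since $\operatorname{div}X\le n$, we conclude that
$$P-n|\Omega|\le C\kappa^{-1}P\varepsilon_1+C\kappa^{\frac1{n-1}}(D+\varepsilon_1).$$
Insert this in (5.10) and choose $\kappa=\kappa(n)$ small. ∎

### 5.5. Proof of Corollary 4

Here constants may depend on $P_0$. Put $\gamma=\|H-\lambda\|_{L^1}$. We may assume that $\gamma$ is small, since otherwise any one unit ball works.

Tile $\mathbb R^n$ by congruent cubes $q$ of volume $2\omega_n$. In each of them, $|\Omega\cap q|^{(n-1)/n}\le C|\Gamma\cap q|$. Summing shows that some $q$ has $|\Omega\cap q|\ge c$, and hence also $|\Gamma\cap q|\ge c$.

Apply Lemma 8 to the unit cubes that meet this $q$. Both $\int_\Gamma\operatorname{div}_\Gamma X$ and $\int_\Omega\operatorname{div}X$ lie in $[c,C]$, and
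$$\int_\Gamma\operatorname{div}_\Gamma X=(n-1)\lambda\int_\Omega\operatorname{div}X+O(\gamma).$$
So $c\le\lambda\le C$.

By (1.3), there is a family with $\mathcal D(\lambda\Omega;\mathbf x)\le C\gamma$. Comparing volumes gives $|\lambda^n-N|\le C\gamma$. Thus $1\le N\le C$ and $|\lambda^{-1}-N^{-1/n}|\le C\gamma$. Scale back and replace the radius $\lambda^{-1}$ by $N^{-1/n}$. ∎

## 6. Sharpness and complements

**The linear rate is optimal.** Consider the ellipsoid with semiaxes $1+t,1-t,1,\dots,1$. All the deficits above are $O(t)$. Its $L^1$ and Hausdorff distances from any ball are at least $ct$, and so is $\mathcal D$.

**The size factors are optimal.** Close a cylinder of length $\Lambda$ and radius $(n-1)/n$ with two fixed smooth caps. The infinite cylinder has $g\equiv1$, and the effect of the caps decays exponentially along the axis. So $\delta\le C$.

Every unit ball has a fixed fraction of its volume outside the cylinder, so $\mathcal D\ge c\Lambda$. Both the volume and the diameter are comparable to $\Lambda$. The factor in Theorem 1 therefore has the right order. For $n\ge3$, the radius $(n-2)/(n-1)$ shows the same for (1.3). Large balls show that the term $\varepsilon^{n/(n-1)}$ in (1.2) is needed.

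**Small overlaps must be allowed.** Flatten a cap of radius $t$ on the unit ball to depth $ct^2$, keeping the curvature bounded. Place two disjoint copies face to face, with centres at distance $2-ct^2$. Then $\int_\Gamma|H-1|\le Ct^{n-1}$, but every union of *disjoint* unit balls is at $L^1$ distance at least $ct^2$. Thus, for $n\ge4$, no linear estimate with disjoint unit balls can hold.

Disjoint balls can still be obtained at a weaker rate. If $D=\mathcal D(\Omega;\mathbf x)$ is small, the bound on overlaps gives $|x_i-x_j|\ge2-CD^{2/(n+1)}$. Take $X$ from Lemma 8 for the cubes meeting $\bigcup_iB_2(x_i)$, and move each $x_i$ to $x_i+CD^{2/(n+1)}X(x_i)$. No mutual distance decreases, and those less than $2$ are multiplied by $1+CD^{2/(n+1)}$. This gives disjoint unit balls with $L^1$ error at most $C(n,N)D^{2/(n+1)}$. We do not claim that this exponent is optimal.

**Integral deficits do not give inclusions.** For $n\ge3$, removing a tiny ball from the centre of $B_1$ produces arbitrarily small deficits in Theorems 1 and 3. So the approximating balls cannot be required to lie in $\Omega$, and $\Gamma$ need not be Hausdorff close to their boundaries.

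**Growth of the Serrin deficit.** The integrand of $\delta$ grows superlinearly as $g\to\infty$. Some such condition is to be expected: Zhang [Z] constructed non-spherical rough domains on which $g=1$ in the distributional sense. We do not claim that the exponent $2-1/(n-1)$ is optimal.

**A quadratic inequality below the two-bubble threshold.** Figalli and Zhang [FZ, Theorem 1.3 and Lemma 2.2] prove that
$$|\Gamma|-n\omega_n\le C\|H-\lambda\|_{L^2(\Gamma)}^2\qquad\text{for all }\lambda\in\mathbb R,$$
provided $|\Omega|=\omega_n$ and $|\Gamma|-n\omega_n+|\Omega\triangle B_1|\le c$.

Assume instead only that $|\Omega|=\omega_n$ and $|\Gamma|\le P_0<2^{1/n}n\omega_n$. If $\|H-\lambda\|_{L^2}$ is small, Corollary 4 forces $N=1$ and supplies their hypothesis after a translation. If it is not small, the inequality is trivial. Their result and ours thus give the quadratic inequality with a constant $C(n,P_0)$. This extends the three-dimensional inequality of [JMOS] to all dimensions.

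## References

[ABR] A. Aftalion, J. Busca, W. Reichel, *Approximate radial symmetry for overdetermined boundary value problems*, Adv. Differential Equations 4 (1999).

[BNST] B. Brandolini, C. Nitsch, P. Salani, C. Trombetti, *On the stability of the Serrin problem*, J. Differential Equations 245 (2008).

[CM] G. Ciraolo, F. Maggi, *On the shape of compact hypersurfaces with almost-constant mean curvature*, Comm. Pure Appl. Math. 70 (2017).

[CMV] G. Ciraolo, R. Magnanini, V. Vespri, *Hölder stability for Serrin's overdetermined problem*, Ann. Mat. Pura Appl. 195 (2016).

[CV] G. Ciraolo, L. Vezzoni, *A sharp quantitative version of Alexandrov's theorem via the method of moving planes*, J. Eur. Math. Soc. 20 (2018).

[DMMN] M. Delgadino, F. Maggi, C. Mihaila, R. Neumayer, *Bubbling with $L^2$-almost constant mean curvature and an Alexandrov-type theorem for crystals*, Arch. Ration. Mech. Anal. 230 (2018).

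[F] W. M. Feldman, *Stability of Serrin's problem and dynamic stability of a model for contact angle motion*, SIAM J. Math. Anal. 50 (2018).

[FZ] A. Figalli, Y. R.-Y. Zhang, *Sharp stability of Alexandrov's theorem for $C^1$ domains in the small-excess regime*, arXiv:2606.13335.

[GL] N. Garofalo, J. L. Lewis, *A symmetry result related to some overdetermined boundary value problems*, Amer. J. Math. 111 (1989).

[GO] A. Gilsbach, M. Onodera, *Linear stability estimates for Serrin's problem via a modified implicit function theorem*, Calc. Var. PDE 60 (2021).

[GP] J. Gonçalves da Silva, G. Poggesi, *Optimal quantitative stability for the anisotropic Alexandrov soap bubble theorem and Heintze–Karcher inequality*, arXiv:2610.39365.

[JMOS] V. Julin, M. Morini, F. Oronzio, E. Spadaro, *A sharp quantitative Alexandrov inequality and applications to volume preserving geometric flows in 3D*, Arch. Ration. Mech. Anal. (2025).

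[JMPS] V. Julin, M. Morini, M. Ponsiglione, E. Spadaro, *The asymptotics of the area-preserving mean curvature and the Mullins–Sekerka flow in two dimensions*, Math. Ann. 387 (2023).

[JN] V. Julin, J. Niinikoski, *Quantitative Alexandrov theorem and asymptotic behavior of the volume preserving mean curvature flow*, Anal. PDE 16 (2023).

[KM] B. Krummel, F. Maggi, *Isoperimetry with upper mean curvature bounds and sharp stability estimates*, Calc. Var. PDE 56 (2017).

[L] G. M. Lieberman, *Boundary regularity for solutions of degenerate elliptic equations*, Nonlinear Anal. 12 (1988).

[MP1] R. Magnanini, G. Poggesi, *Serrin's problem and Alexandrov's Soap Bubble Theorem: enhanced stability via integral identities*, Indiana Univ. Math. J. 69 (2020).

[MP2] R. Magnanini, G. Poggesi, *Nearly optimal stability for Serrin's problem and the Soap Bubble theorem*, Calc. Var. PDE 59 (2020).

[MP3] R. Magnanini, G. Poggesi, *Interpolating estimates with applications to some quantitative symmetry results*, Math. Eng. 5 (2023).

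[MS] J. H. Michael, L. M. Simon, *Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$*, Comm. Pure Appl. Math. 26 (1973).

[P] G. Poggesi, *Bubbling and quantitative stability for Alexandrov's Soap Bubble Theorem with $L^1$-type deviations*, J. Math. Pures Appl.; arXiv:2405.06376.

[R] R. C. Reilly, *Mean curvature, the Laplacian, and soap bubbles*, Amer. Math. Monthly 89 (1982).

[SW] E. M. Stein, G. Weiss, *On the theory of harmonic functions of several variables I*, Acta Math. 103 (1960).

[W] H. F. Weinberger, *Remark on the preceding paper of Serrin*, Arch. Ration. Mech. Anal. 43 (1971).

[Z] Y. R.-Y. Zhang, *Serrin's overdetermined theorem and weak Bernoulli laws without Alt–Caffarelli regularity*, arXiv:2605.02034.
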